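\documentclass[12pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\sz}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The extremal digraphs for the semidegree Caccetta--H\"aggkvist problem with large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every sufficiently large $k$, we determine all digraphs with no directed cycle of length at most $k$, minimum semidegree $r$, and the least possible number $kr+1$ of vertices. They are exactly the digraphs obtained from powers of directed cycles by repeated substitution. In particular, this classifies the directed cages of large girth. We also show that every $n$-vertex digraph with no such cycle and minimum semidegree $(1/k-o(1))n$ is close to one of these digraphs in the edit distance.
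\end{abstract}

\section{Introduction}\label{sec:intro}

A famous conjecture of Caccetta and H\"aggkvist~\cite{CH} asserts that a digraph with minimum outdegree $r$ and no directed cycle of length at most $k$ has at least $kr+1$ vertices. For regular digraphs, this had been conjectured in 1970 by Behzad, Chartrand and Wall~\cite{BCW}. The bound is known for $r\le5$~\cite{HR}, when $k$ is at least about $2r$~\cite{S00}, and for vertex-transitive digraphs~\cite{H81}. Chv\'atal and Szemer\'edi~\cite{CS} and Shen~\cite{S02} proved it up to an additive constant in $k$.

Between the two conjectures lies the version in which both the outdegrees and the indegrees are at least $r$. Its case $k=3$ follows from the recent proof of Seymour's second neighborhood conjecture~\cite{OAI,BCCT}, and larger values of $k$ are listed as open in~\cite{GJK}. Grzesik, R\"odl and Volec~\cite{GRV} studied how large a semidegree can be found in a subgraph of a digraph with large outdegree, and related the normalized form of their question to the Caccetta--H\"aggkvist conjecture.

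The difficulty of these problems is often attributed to the variety of digraphs that attain the bound. Bondy~\cite{B} observed that extremal examples can be substituted into each other, and Razborov~\cite{R} described the resulting infinite family of configurations for $k=3$. Structural results are known for abelian Cayley digraphs~\cite{HLS}, but we are not aware of a classification without a symmetry assumption for any $k\ge3$. In this paper, we show that in the semidegree setting the known list is complete for all large $k$, both exactly and approximately.

\subsection{Notation}

Digraphs have no loops or parallel arcs, but opposite arcs are allowed. They are finite and non-empty, except for the cover defined in Section~\ref{sec:cover} and its subgraphs. Paths and cycles are always directed, and the \emph{girth} is the length of a shortest cycle. We write $\delta^+(G)$ and $\delta^-(G)$ for the minimum outdegree and indegree of $G$. The \emph{minimum semidegree} $\delta^\pm(G)$ is the smaller of the two.

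The \emph{ball} $B_t^+(x)$ is the set of vertices $y$ with $\dist(x,y)\le t$, and its \emph{$j$-th layer} consists of those with $\dist(x,y)=j$. For a set of vertices $Z$, let $\partial^+Z$ be the set of vertices outside $Z$ with an inneighbor in $Z$. The sets $B_t^-(x)$ and $\partial^-Z$ are defined by reversing all arcs.

\subsection{Our results}

Fix $k\ge2$. The known extremal digraphs are constructed as follows.
\begin{enumerate}
\item For $m\ge0$, let $C(m)$ be the digraph on $\Z_{km+1}$ with arcs from each $i$ to $i+1,\dots,i+m$.
\item Given a digraph $H$ on $\{1,\dots,N\}$ and disjoint digraphs $H_1,\dots,H_N$, the \emph{substitution} $H[H_1,\dots,H_N]$ is their union together with all arcs from $H_i$ to $H_j$ for every arc $ij$ of $H$.
\item Let $\cC_k$ be the smallest class that contains every $C(m)$, and contains $H[H_1,\dots,H_N]$ whenever it contains $H,H_1,\dots,H_N$ and all the $H_i$ have the same order.
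\end{enumerate}
By induction, an $n$-vertex member of $\cC_k$ has girth greater than $k$, and all its indegrees and outdegrees equal $(n-1)/k$. The class is closed under reversing all arcs. Our main result is that there are no other examples.

\begin{theorem}\label{thm:main}
There is $k_0$ such that the following holds for all $k\ge k_0$. If an $n$-vertex digraph $G$ has girth greater than $k$, then $n\ge k\,\delta^\pm(G)+1$, with equality if and only if $G\in\cC_k$.
\end{theorem}

Some lower bound on $k$ is necessary, since for $k=2$ every regular tournament attains equality. A \emph{directed cage} is a smallest regular digraph with given degree and girth.

\begin{cor}\label{cor:cage}
Let $k\ge k_0$ and $r\ge1$. The directed cages of degree $r$ and girth $k+1$ are exactly the members of $\cC_k$ with $kr+1$ vertices. The cage is unique if and only if $kr+1$ is not a product of two integers that are greater than $1$ and congruent to $1$ modulo $k$.
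\end{cor}

Our second result is a stability theorem. To compare digraphs $G$ and $H$ of possibly different orders, take a coupling of the uniform distributions on $V(G)$ and $V(H)$, and two independent samples $(u,x)$ and $(v,y)$ from it. The \emph{edit distance} of $G$ and $H$ is the minimum, over all couplings, of the probability that exactly one of $uv$ and $xy$ is an arc.

\begin{theorem}\label{thm:stab}
For all $k\ge k_0$ and $\zeta>0$ there is $\xi>0$ such that every $n$-vertex digraph $G$ with girth greater than $k$ and $\delta^\pm(G)\ge(1/k-\xi)n$ is within edit distance $\zeta$ of a member of $\cC_k$.
\end{theorem}

Both proofs use the following weighted form of the inequality in Theorem~\ref{thm:main}. Throughout the paper, $\lambda:=1/200$.

\begin{theorem}\label{thm:ineq}
If $k\ge k_0$ and an $n$-vertex digraph has girth greater than $k$, then
\[
n-1\ge k\big((1-\lambda)\max\{\delta^+,\delta^-\}+\lambda\min\{\delta^+,\delta^-\}\big).
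\]
\end{theorem}

The idea is to show that a nearly extremal digraph winds around a circle, and to unroll it into an infinite periodic digraph. There we study sets with the smallest boundary, in the spirit of Hamidoune's connectivity method~\cite{H81}. If no boundary is much smaller than the degree, the digraph resembles $C(r)$. Otherwise, a suitable set advances by slightly less than a period in $k$ steps. The vertices that it fails to reach turn out to form one part of a substitution. The only external result we use is the theorem of Chv\'atal and Szemer\'edi.

We construct the infinite digraph in Section~\ref{sec:cover} and analyze it in Section~\ref{sec:move}. Section~\ref{sec:ineq} proves Theorem~\ref{thm:ineq}, and Section~\ref{sec:structure} proves the remaining results. Section~\ref{sec:outro} returns to the normalized semidegree and lists two open problems.

\section{Unrolling a nearly extremal digraph}\label{sec:cover}

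Fix $c:=2500$, $\eta:=10^{-6}$ and $\eps:=10^{-10}$. We always assume that $k$ is sufficiently large. Chv\'atal and Szemer\'edi~\cite{CS} proved that an $n$-vertex digraph with minimum outdegree at least $d>0$ has a cycle of length at most $n/d+c$. Thus every finite digraph $H$ of girth greater than $k$ satisfies
\begin{equation}\label{eq:CS}
|V(H)|\ge(k-c)\max\{\delta^+(H),\delta^-(H)\}.
\end{equation}
We also need a local version, which we use for inneighborhoods as well.

\begin{lemma}\label{lem:ball}
Let $x$ be a vertex of a locally finite digraph of girth greater than $k$, and let $c\le t\le k$. If all vertices of $B^+_{t-1}(x)$ have outdegree at least $d$, then $|B_t^+(x)|\ge(t-c)d$.
\end{lemma}

\begin{proof}
We may assume $d>0$. Replace the arcs leaving each vertex of the $t$-th layer by arcs to all outneighbors of $x$. This gives a digraph on $B_t^+(x)$ with minimum outdegree at least $d$. A cycle using a new arc has to pass from the first layer to the $t$-th one, so the girth is at least $t$. Now apply the theorem of Chv\'atal and Szemer\'edi.
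\end{proof}

\begin{lemma}\label{lem:circle}
There is $\xi_0>0$ such that every $n$-vertex digraph $G$ with girth greater than $k$ and $\delta^\pm(G)\ge(1-\xi_0)n/k$ admits a map $\varphi:V(G)\to\R/\Z$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\varphi(v)-\varphi(u)\equiv\psi$ with $\psi\in[\eps,1-\eps]$, then $|\dist(u,v)-\psi k|\le\eps k/2$.
\item At most $(\ell+\eps/2)n$ vertices are mapped to any interval of length $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
We let $k\to\infty$ and $\xi_0\to0$. All error terms are uniform over the vertices. Put $\rho(x,y):=\min\{\dist(x,y),k\}/k$. This function satisfies the triangle inequality, and $\rho(x,y)+\rho(y,x)\ge1$ for $x\ne y$. Let $Y$ and $Z$ be independent uniformly random vertices, and let $\|\cdot\|$ be the distance to the nearest integer.

By Lemma~\ref{lem:ball}, the balls $B_t^+(x)$ and $B_t^-(x)$ have at least $(t/k-o(1))n$ vertices for all $t\le k$. Since $B_t^+(x)\cap B^-_{k-t}(x)=\{x\}$, they have $(t/k+o(1))n$ vertices. Hence, for every $x$, both $\rho(x,Y)$ and $\rho(Y,x)$ are asymptotically uniform on $[0,1]$. Their sum has mean $1+o(1)$ and is at least $1$ unless $Y=x$, so
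\begin{equation}\label{eq:sum}
\E\,|\rho(x,Y)+\rho(Y,x)-1|=o(1).
\end{equation}

Let $\tau:=\rho(x,Y)+\rho(Y,Z)+\rho(Z,x)$, and let $\tau'$ be the same sum with $Y$ and $Z$ exchanged. With high probability, $\tau,\tau'\ge1$ by the triangle inequality, and $\tau+\tau'=3+o(1)$ by~\eqref{eq:sum}. So $|\tau-3/2|\le1/2+o(1)$ with high probability. Conditioning on $Y$ or on $Z$ shows that the three summands of $\tau$ are asymptotically uncorrelated. Therefore $\E(\tau-3/2)^2=3/12+o(1)$, which forces $\E\|\tau\|=o(1)$. Using~\eqref{eq:sum} again, we get for every $x$ that
\begin{equation}\label{eq:cocycle}
\E\,\|\rho(Y,Z)-\rho(x,Z)+\rho(x,Y)\|=o(1).
\end{equation}

Fix a vertex $w$, and set $\theta(y):=\rho(w,y)$ and $f_x(y):=\theta(y)-\rho(x,y)$. Comparing~\eqref{eq:cocycle} for $x$ and for $w$ gives $\E\|f_x(Z)-f_x(Y)\|=o(1)$. So there is $\varphi(x)\in\R/\Z$ with $\E\|f_x(Z)-\varphi(x)\|=o(1)$. Together with~\eqref{eq:sum}, this yields
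\begin{equation}\label{eq:phi}
\E\|\rho(x,Z)-\theta(Z)+\varphi(x)\|=o(1),\quad \E\|\rho(Z,x)-\varphi(x)+\theta(Z)\|=o(1).
\end{equation}
Average the first estimate over $x=Y$ and compare it with~\eqref{eq:cocycle} for $w$. We obtain $\E\|\varphi(Y)-\theta(Y)\|=o(1)$, and (b) follows.

For (a), choose $z$ with $\rho(u,z)\in[\eps/8,\eps/4]$ such that the first expression in~\eqref{eq:phi} for $x=u$ and the second for $x=v$ are both at most $\eps/100$. Then $\rho(z,v)$ is within $\eps/50$ of $\psi-\rho(u,z)$ modulo $1$. The latter number lies in $[3\eps/4,1-\eps]$, so this also holds in $\R$. Hence $\rho(u,v)\le\psi+\eps/50$. In the same way $\rho(v,u)\le1-\psi+\eps/50$, and so $\rho(u,v)\ge\psi-\eps/50$.
\end{proof}

\subsection{The cover}

From now on, $G$ is an $n$-vertex digraph of girth greater than $k$, and
\[
r:=\delta^+(G),\qquad r':=\delta^\pm(G),\qquad \nu:=r-r',\qquad \sigma:=n-1-k(r-\lambda\nu).
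\]
We assume that $r\ge1$ and $\sigma\le r$. Then $n\le(k+2)r$, and~\eqref{eq:CS} gives $\lambda k\nu\le(c+2)r$. In particular, $r'\ge0.99r$ and Lemma~\ref{lem:circle} applies. By part (a), $\varphi$ changes by less than $\eps$ along every arc.

The \emph{cover} $\tG$ has the vertices $(v,s)\in V(G)\times\R$ with $s\equiv\varphi(v)$ modulo $1$. It has an arc from $(u,s)$ to $(v,s')$ if $uv$ is an arc of $G$ and $|s'-s|<\eps$. We call $h(v,s):=s$ the \emph{height}, and let $T$ be the automorphism that increases all heights by $1$. The cover has the same degrees as $G$, and its girth is greater than $k$. Unless stated otherwise, all vertices and sets below belong to $\tG$.

Set $a:=\fl{(1-3\eps)k}$ and $j_0:=\lceil7\eps k\rceil$. The cover has the following properties.
\begin{enumerate}[label=(C\arabic*)]
\item If $\dist(x,y)\le a$, then $-\eps<h(y)-h(x)<1-2\eps$.
\item If $\eps\le h(y)-h(x)\le1/2$, then $\dist(x,y)\le(h(y)-h(x)+\eps)k$.
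\item At most $(\ell+\eps)kr$ vertices have heights in a given interval of length $\ell<1$.
\end{enumerate}
Indeed, consider the first vertex $y$ violating (C1) on a path from $x$. Then $h(y)-h(x)$ lies in $[1-2\eps,1-\eps]$ modulo $1$, so the path is longer than $a$ by Lemma~\ref{lem:circle}(a). For (C2), lift a shortest path of $G$ and use (C1) to identify its end. Property (C3) is Lemma~\ref{lem:circle}(b). All three properties are preserved if we reverse the arcs and negate the heights.

A set is \emph{bounded above} or \emph{below} if its heights are. A \emph{half-line} is a set that is bounded above and contains all vertices of sufficiently small height. For a half-line $S$, put $F(S):=S\cup\partial^+S$. With $\Omega:=\{y:h(y)\le0\}$, define $\sz S:=|S\setminus\Omega|-|\Omega\setminus S|$, and note that $\sz{TS}=\sz S+n$. For $j\ge j_0$, let
\[
R_j(x):=B_j^+(x)\cup\{y:h(y)\le h(x)+5\eps\}.
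\]
By (C2), the ball $B^+_{j_0}(x)$ contains all vertices with heights in $[h(x)+\eps,h(x)+6\eps]$. This gives one more property.
\begin{enumerate}[label=(C\arabic*),start=4]
\item For $j\ge j_0$ we have $F(R_j(x))=R_{j+1}(x)$, and $\partial^+R_j(x)$ lies in the $(j+1)$-st layer of $x$.
\end{enumerate}

Let $\kappa$ be the smallest among the numbers $|\partial^+Z|$ for non-empty $Z$ bounded above and $|\partial^-Z|$ for non-empty $Z$ bounded below. Define
\[
\gamma:=r-\kappa\qquad\text{and}\qquad b(S):=|\partial^+S|-\kappa\ge0 .
\]
Singletons show that $\kappa\le r'$, so $\gamma\ge\nu$. By (C1), balls of radius at most $a$ project injectively to $G$. The girth condition therefore gives
\begin{equation}\label{eq:two}
n\ge|B_j^+(x)|+|B^-_{k-j}(x)|-1\qquad\text{for } k-a\le j\le a.
\end{equation}
Every layer is the boundary of a ball, so it has at least $\kappa$ vertices. Hence
\begin{equation}\label{eq:e}
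e:=n-1-k\kappa=\sigma+k\gamma-\lambda k\nu\ge0 .
\end{equation}

\section{Moving a half-line}\label{sec:move}

In this section we assume in addition that $\gamma\ge1$ and $\sigma\le\gamma$. By~\eqref{eq:e},
\begin{equation}\label{eq:budget}
n-k\kappa\le(1+\eps)k\gamma-\lambda k\nu .
\end{equation}
A set is \emph{closed} if no arc enters it. A half-line is \emph{narrow} if there is an interval of heights of length $5\eps$, called its \emph{transition}, such that the half-line contains all vertices below the interval and none above it.

\subsection{Finding a half-line with small boundaries}

\begin{lemma}\label{lem:top}
Let $Z\neq\emptyset$ have maximum height $H$, and let $|\partial^+Z|\le1.1r$.
\begin{enumerate}[label=(\alph*)]
\item Some vertex of $Z$ has at most $5\eps r$ outneighbors in $Z$, and every such vertex has height greater than $H-3\eps$.
\item If $Z$ is a half-line, then $F(Z)$ is narrow.
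\end{enumerate}
\end{lemma}

\begin{proof}
Consider the ball of radius $\fl{k/2}$ in $\tG[Z]$ around a highest vertex. By (C1) its heights lie in $(H-\eps,H]$, so by (C3) it has at most $2\eps kr$ vertices. By Lemma~\ref{lem:ball}, one of them has at most $5\eps r$ outneighbors in $Z$. Thus at least $0.9r$ vertices of $\partial^+Z$ are higher than $H-2\eps$, and at most $r/5$ are not. Any vertex as in (a) therefore has an outneighbor higher than $H-2\eps$, which proves (a).

For (b), let $w$ be a lowest vertex outside $F(Z)$, and suppose $h(w)\le H-4\eps$. In $\tG-F(Z)$, the ball $B^-_{\fl{k/2}}(w)$ has heights in $[h(w),h(w)+\eps)$. The inneighbors of its vertices are outside $Z$ and lower than $H-2\eps$, so at most $r/5$ of them belong to $F(Z)$. By Lemma~\ref{lem:ball} the ball has at least $(\fl{k/2}-c)r/2$ vertices, contrary to (C3). Hence $[H-4\eps,H+\eps]$ is a transition of $F(Z)$.
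\end{proof}

\begin{lemma}\label{lem:count}
Let $Z\neq\emptyset$ be bounded above with $|\partial^+Z|\le r$. Let $x\in Z$ have the fewest outneighbors in $Z$, say $d$. Then $r-|\partial^+Z|\le d\le2\gamma$, all but at most $d$ vertices of $\partial^+Z$ are outneighbors of $x$, and
\begin{align}
n&\ge(a-c)d+|B_a^+(x)\setminus Z|+(k-a)\kappa,\label{eq:raw}\\
n-k\kappa&\ge(1-11\eps)kd+\sum_{j=j_0}^{a-1}b(R_j(x)).\label{eq:count}
\end{align}
\end{lemma}

\begin{proof}
The vertex $x$ has at least $r-d$ outneighbors in $\partial^+Z$. This gives the lower bound on $d$ and the assertion on $\partial^+Z$. Lemma~\ref{lem:ball} applied in $\tG[Z]$ gives $|B_a^+(x)\cap Z|\ge(a-c)d$, so~\eqref{eq:raw} follows from~\eqref{eq:two}.

For $0\le j<j_0$, the boundary of $Z\cup B_j^+(x)$ has at least $\kappa$ vertices, and all but at most $d$ of them lie in the $(j+1)$-st layer of $x$. For $j\ge j_0$ we have $Z\subseteq R_j(x)$ by Lemma~\ref{lem:top}(a). So by (C4), the $(j+1)$-st layer has at least $\kappa+b(R_j(x))$ vertices outside $Z$. Substituting these bounds into~\eqref{eq:raw} proves~\eqref{eq:count}, because $a-c-j_0\ge(1-11\eps)k$. Finally, \eqref{eq:budget} and~\eqref{eq:count} imply $d\le2\gamma$.
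\end{proof}

Lemmas~\ref{lem:top}(a) and~\ref{lem:count} also hold, with the same proofs, in the reversed cover with $r'$ in place of $r$.

\begin{lemma}\label{lem:start}
We have $\nu\le\eta\gamma$, $\gamma\le6\eps r$ and $n-k\kappa\ge(1-11\eps)k\gamma$. Moreover, there is a half-line $S_0$ with $\sum_{j=0}^{\fl{k/2}}b(F^j(S_0))\le\eta k\gamma$.
\end{lemma}

\begin{proof}
Among non-empty sets bounded above, let $Z$ minimize $|\partial^+Z|$. Write $|\partial^+Z|=\kappa+\beta$, so that $0\le\beta\le\gamma$. Apply Lemma~\ref{lem:count} to $Z$. We have $d\ge\gamma-\beta$, and the sum in~\eqref{eq:count} has at least $(1-11\eps)k$ terms, each at least $\beta$. Thus $n-k\kappa\ge(1-11\eps)k\gamma$. Comparing with~\eqref{eq:budget} gives $\nu\le12\eps\gamma/\lambda=2400\eps\gamma$.

Suppose $\beta>0$. Then $\kappa$ is attained by a set bounded below, and we apply the reversed form of~\eqref{eq:count} to it. Its terms have the form $|\partial^-U|-\kappa$, where $U$ is the complement of a half-line. The complement of $U\cup\partial^-U$ is a half-line whose boundary is contained in $\partial^-U$, so each term is again at least $\beta$. Hence $(1-11\eps)(\gamma-\nu+\beta)\le(1+\eps)\gamma$.

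In either case $\beta\le2413\eps\gamma$. Returning to $Z$, the sum in~\eqref{eq:count} is at most $12\eps k\gamma+k\beta\le\eta k\gamma$. By (C4) we may take $S_0:=R_{j_0}(x)$. Also $\gamma-\beta\le d\le5\eps r$ by Lemma~\ref{lem:top}, whence $\gamma\le6\eps r$.
\end{proof}

\subsection{Small boundaries exclude backward arcs}

\begin{lemma}\label{lem:closed}
Let $S$ be a half-line and $A:=F(S)$. Suppose that both $b(S)$ and $b(A)$ are at most $\min\{r/20,k\gamma/100\}$, and that one of them is at most $\gamma/2$. Then $A$ is narrow and closed.
\end{lemma}

\begin{proof}
Narrowness follows from Lemma~\ref{lem:top}(b). Let $U$ be the complement of $A$, and note that $\partial^-U\subseteq\partial^+S$. Suppose there is an arc $yz$ with $y\in U$ and $z\in A$. With $t:=\fl{k/2}-1$, let $P$ be the ball $B_t^+(z)$ in $\tG[A]$, and let $Q$ be the ball $B_t^-(y)$ in $\tG[U]$. By narrowness, (C1) and (C3), each of $P$ and $Q$ has at most $8\eps kr$ vertices.

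There is no arc from $P$ to $Q$, since it would close a cycle of length at most $k$. Put $p:=|P\cap\partial^-U|$ and $q:=|Q\cap\partial^+A|$. Then every vertex of $P$ has at least $d_P$ outneighbors in $A$, and every vertex of $Q$ has at least $d_Q$ inneighbors in $U$, where
\[
d_P:=\gamma-b(A)+q,\qquad d_Q:=\gamma-\nu-b(S)+p .
\]
Lemma~\ref{lem:ball} gives $d_P,d_Q\le17\eps r$, and so $p,q\le r/10$.

We claim that the ball $B^+_{\fl{k/4}}(z)$ in $\tG[A]$ lies in $\partial^-U$. Suppose it contains $w\notin\partial^-U$, and consider the ball $B^+_{\fl{k/5}}(w)$ in $\tG[A\setminus\partial^-U]$. Its vertices have all their outneighbors in $P$, and at most $p$ of them in $\partial^-U$. By Lemma~\ref{lem:ball} this ball has at least $(\fl{k/5}-c)r/2>|P|$ vertices, which is impossible.

The claim and Lemma~\ref{lem:ball} give $p\ge kd_P/5$. Symmetrically, $q\ge kd_Q/5$. By assumption $d_P\ge\gamma/2$ or $d_Q\ge\gamma/3$, so $M:=\max\{p,q\}\ge k\gamma/15$. In particular $b(S),b(A)\le M/2$. If $M=p$, then $d_Q\ge M/2$ and $q\ge kM/10>M$. The case $M=q$ gives a contradiction in the same way.
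\end{proof}

\begin{lemma}\label{lem:renew}
If a half-line $S$ satisfies $b(F^j(S))\le\gamma/2$ for $j=0,1,2$, then $k\gamma\le3r$ and
\[
\sum_{j=0}^{a-1}b(F^j(S))\le k\,b(S)+5\eps k\gamma .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:closed}, both $F(S)$ and $F^2(S)$ are closed. The set $L:=F^2(S)\setminus F(S)$ satisfies $0<|L|\le r$. Its outneighbors lie in $L\cup\partial^+F^2(S)$, so $\delta^+(\tG[L])\ge\gamma/2$. Now~\eqref{eq:CS} gives $k\gamma\le3r$.

Take $x$ and $d$ from Lemma~\ref{lem:count} for $Z=S$. We claim that $L\subseteq B_2^+(x)$. Suppose $z\in L$ is a counterexample. All inneighbors of $z$ lie in $F^2(S)\setminus S$, and at most $d\le2\gamma$ of them lie in $\partial^+S$. So at least $r-3\gamma$ of them lie in $L$. The ball $B^+_{k-1}(z)$ in $\tG[L]$ contains none of them, and by Lemma~\ref{lem:ball} it has more than $3\gamma$ vertices. This contradicts $|L|\le r$.

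A path from $S$ can leave $F(S)$ only through $L$, and only after at least two steps. Hence $B_a^+(x)$ contains $F^a(S)\setminus F(S)$, as well as all but at most $d$ vertices of $\partial^+S$. By~\eqref{eq:raw},
\[
n-k\kappa\ge(a-c-1)d+\sum_{j=0}^{a-1}b(F^j(S)).
\]
The lemma follows from $d\ge\gamma-b(S)$ and~\eqref{eq:budget}.
\end{proof}

\subsection{The gap left after $k$ steps}

Take $S_0$ from Lemma~\ref{lem:start}, and put $S_t:=F^t(S_0)$ and $b_t:=b(S_t)$. For $t\ge1$, let $\Sigma_t:=b_{t-1}+\dots+b_{t-1+\fl{k/2}}$. We claim that for $\eta\le M\le100\eta$,
\begin{equation}\label{eq:extend}
\Sigma_t\le Mk\gamma\quad\text{implies}\quad b_{t-1}+\dots+b_{t+k}\le15Mk\gamma .
\end{equation}
Indeed, by averaging there is $u$ with $k/4\le u-t+1\le k/2-3$ and $b_u+b_{u+1}+b_{u+2}\le13M\gamma$. Lemma~\ref{lem:renew} gives $b_u+\dots+b_{u+a-1}\le14Mk\gamma$, and $u+a-1\ge t+k$. Since $\Sigma_1\le\eta k\gamma$, this application of the lemma also shows that $k\gamma\le3r$.

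Call $t\ge1$ \emph{controlled} if $b_{t-1}+\dots+b_{t+k}\le1500\eta k\gamma$. Call it \emph{good} if, in addition, $b_t\le\gamma/2$ and $b_{t+k-1}\le\gamma/2$. Define
\[
K_t:=TS_t\setminus S_{t+k},\qquad w_t:=|S_{t+k}\setminus TS_t| .
\]

\begin{lemma}\label{lem:gap}
If $t$ is good, then $S_t$ and $S_{t+k}$ are narrow and closed, and
\[
0<|K_t|=n-k\kappa-\sum_{j=t}^{t+k-1}b_j+w_t<n .
\]
Moreover, $\tG[K_t]$ has minimum outdegree at least $d_t^+:=\gamma-b_t+w_t$ and minimum indegree at least $d_t^-:=\gamma-\nu-b_{t+k-1}$.
\end{lemma}

\begin{proof}
As $k\gamma\le3r$, Lemma~\ref{lem:closed} applies to $S_{t-1}$ and to $S_{t+k-1}$. So $A:=TS_t$ and $B:=S_{t+k}$ are narrow and closed. Let $W:=B\setminus A$. Then
\[
|K_t|-|W|=\sz A-\sz B=n-\sum_{j=t}^{t+k-1}(\kappa+b_j),
\]
which is positive by Lemma~\ref{lem:start} and is less than $n$.

The inneighbors of $K_t$ lie in $A$. Those outside $K_t$ lie in $B\setminus S_{t+k-1}$, a set of size $\kappa+b_{t+k-1}$. This gives the bound on indegrees. The outneighbors of $K_t$ avoid $B$, so those outside $K_t$ lie in $\partial^+A\setminus W$. Hence
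\begin{equation}\label{eq:outK}
\delta^+(\tG[K_t])\ge\gamma-b_t+|W\cap\partial^+A| .
\end{equation}
If $W=\emptyset$, we are done.

Otherwise both $A\setminus B$ and $B\setminus A$ are non-empty, so the transitions of $A$ and $B$ intersect. By (C3), each of $K_t$ and $W$ has at most $11\eps kr<n$ vertices. Then~\eqref{eq:CS} and~\eqref{eq:outK} give $|W\cap\partial^+A|\le12\eps r$. A vertex of $W\setminus\partial^+A$ has all its inneighbors in $W$, so at least $r/2$ of them in $W\setminus\partial^+A$. By~\eqref{eq:CS} and the bound on $|W|$, there is no such vertex. Thus $W\subseteq\partial^+A$, and~\eqref{eq:outK} completes the proof.
\end{proof}

\subsection{A potential function}

Fix $\mu\in\{\lambda,2\lambda\}$, where we use $\mu=2\lambda$ only if $\nu=0$. Define
\[
\Psi_t:=\sum_{j=0}^{k-2}\big((1-\mu)k-1-j\big)b_{t+j}.
\]
Then
\begin{equation}\label{eq:Delta}
\Delta_t:=\Psi_t-\Psi_{t+1}=(1-\mu)kb_t+\mu kb_{t+k-1}-\sum_{j=t}^{t+k-1}b_j .
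\end{equation}
If $t$ is controlled but not good, then
\begin{equation}\label{eq:notgood}
\Delta_t\ge(\mu/2-1500\eta)k\gamma\ge\gamma .
\end{equation}
If $t$ is good, then Lemma~\ref{lem:gap}, \eqref{eq:e} and the equality $\mu\nu=\lambda\nu$ give
\begin{equation}\label{eq:good}
\sigma+\Delta_t=\Big[|K_t|-1-k\big((1-\mu)d_t^++\mu d_t^-\big)\Big]+\big((1-\mu)k-1\big)w_t .
\end{equation}

\begin{lemma}\label{lem:persist}
If $\Psi_u\le\Psi_1+\eta k^2\gamma$ for all $1\le u<t$, then $t$ is controlled and $|\Psi_t|\le1500\eta k^2\gamma$.
\end{lemma}

\begin{proof}
Since $\Sigma_1\le\eta k\gamma$, we get $\Psi_1\le15\eta k^2\gamma$ from~\eqref{eq:extend}. We show by induction that $\Sigma_u\le100\eta k\gamma$ for all $u\le t$. If this holds for some $u<t$, then $u$ is controlled by~\eqref{eq:extend}. All coefficients in $\Psi_u$ are at least $-k/100$, and those of the terms of $\Sigma_{u+1}$ are at least $0.4k$. Hence
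\[
16\eta k^2\gamma\ge\Psi_u\ge0.4k\,\Sigma_{u+1}-15\eta k^2\gamma,
\]
and so $\Sigma_{u+1}\le100\eta k\gamma$. Thus $t$ is controlled by~\eqref{eq:extend}, which also bounds $|\Psi_t|$.
\end{proof}

\section{Proof of Theorem~\ref{thm:ineq}}\label{sec:ineq}

Let $G$ be a counterexample with the fewest vertices. Reversing the arcs if necessary, assume $\delta^+(G)\ge\delta^-(G)$. Then $\sigma<0$ and $r\ge1$, and~\eqref{eq:e} gives $\gamma\ge1$. So Section~\ref{sec:move} applies, and we take $\mu=\lambda$.

If $t$ is good, then $\tG[K_t]$ has girth greater than $k$ and fewer vertices than $G$. It therefore satisfies the theorem, so the square bracket in~\eqref{eq:good} is non-negative. Together with~\eqref{eq:notgood}, this shows that $\Delta_t\ge\min\{\gamma,-\sigma\}>0$ for every controlled $t$. By Lemma~\ref{lem:persist} and induction, every $t$ is controlled and the sequence $\Psi_t$ is bounded. But it decreases by a fixed positive amount in every step, a contradiction. \qed

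\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:stab}}\label{sec:structure}

The inequality in Theorem~\ref{thm:main} follows from Theorem~\ref{thm:ineq}. In this section $k$ is fixed, and implicit constants may depend on it. We reverse the arcs if necessary so that $\delta^+(G)=\delta^\pm(G)=r$. Then $\nu=0$, $\sigma=n-1-kr\ge0$ and $e=\sigma+k\gamma$. We distinguish two cases based on the size of $\gamma$.

\subsection{When all boundaries are large}

\begin{prop}\label{prop:round}
If $r\ge1$ and $\sigma\le r$, then the vertices of $G$ can be labeled bijectively by $\Z_n$ so that every arc increases the label by an integer in $[-O(e),\,r+O(e)]$.
\end{prop}

\begin{proof}
Fix a vertex $x$ of the cover, and apply~\eqref{eq:two} with $j=\fl{k/2}$. Every layer of the two balls has between $\kappa$ and $\kappa+e$ vertices, and the projections of the balls miss at most $e$ vertices of $G$. By (C4), for $j_0\le i<j$, at most $e$ vertices of the $(i+1)$-st layer of $B_j^+(x)$ have height at most $h(x)+5\eps$. The symmetric statement holds for $B^-_{k-j}(x)$. By (C1), a vertex $y$ with $|h(y)-h(x)|<\eps$ lies in one of the two balls whenever some translate $T^iy$ does. So all but $O(e)$ such vertices lie in $B^+_{j_0}(x)\cup B^-_{j_0}(x)$.

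Write $y\prec x$ if $y\neq x$ and either $h(y)\le h(x)-\eps$ or $\dist(y,x)\le j_0$. We have shown that every vertex is incomparable with at most $f$ other vertices, where $f=O(e)$ is an integer. By (C1) and (C2),
\begin{equation}\label{eq:prec}
\begin{gathered}
y\prec x\ \text{ implies }\ h(x)>h(y)-\eps,\\
y\prec x\ \text{ and }\ h(x)<h(y)+2\eps\ \text{ imply }\ \dist(y,x)\le j_0 .
\end{gathered}
\end{equation}
Hence $\prec$ has no cycle of length two or three, since such a cycle would yield a closed walk of length at most $3j_0\le k$.

The set $P(x):=\{y:y\prec x\}$ is a half-line. If $y\prec x$, then all vertices of $P(y)\setminus P(x)$ are incomparable with $x$. Therefore
\begin{equation}\label{eq:past}
\sz{P(x)}-\sz{P(y)}\ge|P(x)\setminus P(y)|-f\ge1-f .
\end{equation}
Let $\pi:V(\tG)\to\Z$ be a bijection that lists the vertices in non-decreasing order of $\sz{P(\cdot)}$. We break ties by a fixed ordering of $V(G)$, so that $\pi(Tx)=\pi(x)+n$.

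We claim that $y\prec x$ implies $\pi(y)<\pi(x)+O(e)$. Suppose $\pi(y)>\pi(x)$, and let $Z$ consist of the vertices listed from $x$ to $y$. By~\eqref{eq:past}, $f\ge1$ and the values of $\sz{P(\cdot)}$ on $Z$ differ by at most $f$. Some $u\in Z$ has a set $Z'$ of at least $(|Z|-1-f)/2$ predecessors in $Z$. Unless $Z'$ is empty, some $v\in Z'$ has at least $(|Z'|-1-f)/2$ successors in $Z'$. These lie in $P(u)\setminus P(v)$, so~\eqref{eq:past} gives $|Z|=O(f)$. This proves the claim. In particular, $\pi$ decreases by at most $O(e)$ along any arc.

For $1\le i<j_0$, let $z_i$ be the last listed vertex of $B_i^+(x)$. At least $r-O(e)$ outneighbors of $z_i$ are listed after $z_i$. They lie in the $(i+1)$-st layer of $x$, which has at most $r+e$ vertices. So only $O(e)$ vertices of that layer are listed before $z_1$. Consequently, at most $r+O(e)$ vertices $y\in B^+_{j_0}(x)\setminus\{x\}$ satisfy $\pi(y)\le\pi(z_1)$.

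On the other hand, by the claim, all but $O(e)$ vertices $y$ with $\pi(x)<\pi(y)\le\pi(z_1)$ satisfy $x\prec y$, and also $y\prec z_1$ or $y=z_1$. By~\eqref{eq:prec}, these vertices belong to $B^+_{j_0}(x)$. Hence $\pi(z_1)\le\pi(x)+r+O(e)$, and $\pi$ modulo $n$ is the required labeling.
\end{proof}

\subsection{When some boundary is small}

The \emph{quotient} of $G$ by a partition of $V(G)$ has the parts as its vertices. It has an arc from one part to another whenever $G$ has an arc between them in that direction. The next statement concerns a sequence of digraphs, and $o(n)$ denotes a quantity whose ratio to $n$ tends to $0$ along the sequence. Constant sequences are allowed.

\begin{prop}\label{prop:parts}
Consider a sequence of digraphs $G$ as above with $r\ge1$, $\sigma=o(n)$, and $\gamma/n$ bounded away from $0$. Along a subsequence, there is a fixed $m\ge1$ and a partition of $V(G)$ into $N=km+1<n$ parts of size $n/N+o(n)$ whose quotient has girth greater than $k$ and minimum semidegree at least $m$.
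\end{prop}

\begin{proof}
Eventually $\sigma\le\min\{r,\gamma\}$, so Section~\ref{sec:move} applies. This time we take $\mu=2\lambda$. If $t$ is good, then Theorem~\ref{thm:ineq} shows that the square bracket in~\eqref{eq:good} is at least $\lambda k|d_t^+-d_t^-|$. Hence
\begin{equation}\label{eq:margin}
\sigma+\Delta_t\ge w_t+|b_t-b_{t+k-1}-w_t| .
\end{equation}
Together with~\eqref{eq:notgood}, this gives $\Delta_t\ge-\sigma$ for every controlled $t$. Choose $\omega\to\infty$ with $\omega\sigma=o(n)$. By Lemma~\ref{lem:persist} and induction, all $t\le\omega$ are controlled, and the non-negative numbers $\sigma+\Delta_t$ with $t<\omega$ sum to $O(n)$.

Fix an integer $J$ such that $Jk\gamma\ge6n$ along the sequence. There is a block $I=\{t_0,\dots,t_0+Jk\}$ on which $\sigma+\Delta_t=o(n)$. By~\eqref{eq:notgood}, all $t\in I$ are good. By~\eqref{eq:margin} and~\eqref{eq:Delta}, they satisfy
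\[
w_t=o(n),\qquad b_{t+k-1}=b_t+o(n),\qquad \sum_{j=t}^{t+k-1}b_j=kb_t+o(n).
\]
Subtracting the last relation for $t$ from the one for $t+1$, and using the middle relation for $t+1$, gives $b_{t+1}=b_t+o(n)$. Put $d:=\gamma-b_{t_0}\ge\gamma/2$ and
\[
s:=n-k(\kappa+b_{t_0})=kd+1+\sigma .
\]
By Lemma~\ref{lem:gap}, for every $t\in I$ the digraph $\tG[K_t]$ has $s+o(n)$ vertices and minimum semidegree at least $d-o(n)$.

By~\eqref{eq:CS}, every initial and every terminal strong component of $\tG[K_t]$ contains more than half of its vertices. So $\tG[K_t]$ is strongly connected. Closed sets are unions of strong components of $\tG$, and $K_t$ is a difference of two closed sets. Therefore $K_t$ is a strong component of $\tG$.

We next show that all strong components arise in this way. For $0\le j\le J$, let $X_j:=T^{-j}S_{t_0+jk}$. Then
\[
X_{j-1}\setminus X_j=T^{-j}K_{t_0+(j-1)k}\qquad\text{and}\qquad \sz{X_0}-\sz{X_J}=Js+o(n)>2n .
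\]
Since $X_0$ and $X_J$ are narrow, $X_0\setminus X_J$ contains all vertices in some interval of heights of length $1$. Each of them lies in some $X_{j-1}\setminus X_j$. Thus every strong component of $\tG$ is a translate of some $K_t$ with $t,t+k\in I$.

The strong components are finite and are permuted by $T$. So they project injectively to $G$, and their projections partition $V(G)$ into parts of size $s+o(n)$. Let $N$ be the number of parts. The set $S_{t_0+1}\setminus S_{t_0}$ is a difference of closed sets, so it consists of some number $m\ge1$ of strong components. Both $N$ and $m$ are bounded, and we pass to a subsequence on which they are constant. From $\kappa+b_{t_0}=ms+o(n)$ and $n=Ns+o(n)$ we obtain $N=km+1$. Also $N<n$, since $s\ge k\gamma/2$.

By~\eqref{eq:CS}, every part contains a vertex with at most $s/2$ outneighbors inside the part. As $r\ge ms-o(n)$, this vertex has outneighbors in at least $m$ other parts. The same argument applies to inneighbors. Hence the quotient has minimum semidegree at least $m$.

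Finally, suppose the quotient has a cycle of length $\ell\le k$. It lifts to strong components $Q_0,\dots,Q_\ell$, where each is distinct from the next and sends an arc to it. We may assume that $Q_0=K_t$ with $t,t+k\in I$, and that $Q_\ell=T^iK_t$ for some integer $i$. Strong components form no cycle, so $i\ne0$. Note that every narrow half-line $S$ satisfies $T^{-1}S\subseteq S$.

If $i<0$, then $Q_\ell\subseteq T^{i+1}S_t\subseteq S_{t+k}$. This is impossible, because $S_{t+k}$ is closed and disjoint from $Q_0$. If $i>0$, then $Q_\ell$ is disjoint from $T^iS_{t+k}\supseteq TS_{t+k}$. However, the sets $TS_{t+j}$ are closed for $j\le k$, so $Q_j\subseteq TS_{t+j}$ by induction on $j$. In particular $Q_\ell\subseteq TS_{t+k}$, a contradiction.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It remains to show that $n=kr+1$ implies $G\in\cC_k$. We use induction on $n$, the case $n=1$ being trivial. Here $\sigma=0$. If $\gamma=0$, then $e=0$, and Proposition~\ref{prop:round} shows that $G$ is a spanning subgraph of $C(r)$. Comparing degrees gives $G=C(r)$.

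If $\gamma>0$, apply Proposition~\ref{prop:parts} to the constant sequence $G,G,\dots$. We obtain a partition into $N=km+1$ parts $V_1,\dots,V_N$ of size exactly $s=n/N$. By induction, the quotient $H$ belongs to $\cC_k$, so it is $m$-regular. Consequently, each $G[V_i]$ has minimum semidegree at least $r-ms=(s-1)/k$, and it also belongs to $\cC_k$ by induction. Now $G$ is a spanning subgraph of the $r$-regular digraph $H[G[V_1],\dots,G[V_N]]\in\cC_k$, so the two are equal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cage}]
Every member of $\cC_k$ with more than one vertex contains some $C(m)$ with $m\ge1$, so its girth is exactly $k+1$. The first assertion now follows from Theorem~\ref{thm:main}. If $kr+1$ has no factorization as in the statement, then $C(r)$ is the only member of this order.

Suppose that $kr+1=(km+1)(kd+1)$ with $m,d\ge1$. Call an arc \emph{short} if its ends have exactly $r-1$ common outneighbors. The short arcs of $C(r)$ form a Hamilton cycle. In $C(m)[C(d),\dots,C(d)]$, the ends of an arc between different parts have at most $r-(kd+1)$ common outneighbors, so no such arc is short. Hence the two cages are not isomorphic.
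\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $D(G)$ be the infimum, over all $H\in\cC_k$ and all couplings, of the probability that $uv$ is an arc of $G$ and $xy$ is not an arc of $H$. A random pair is an arc with probability at least $1/k-\xi$ in $G$, and less than $1/k$ in $H$. So the infimum of the edit distances from $G$ to members of $\cC_k$ is at most $2D(G)+\xi$.

Let $D^*$ be the limit, as $\xi\to0$, of the supremum of $D(G)$ over the digraphs in the theorem. It suffices to show that $D^*=0$. Take a sequence with $\xi\to0$ and $D(G)\to D^*$. It satisfies $\sigma=o(n)$. Passing to a subsequence, either $\gamma=o(n)$ or $\gamma/n$ is bounded away from $0$.

In the first case $e=o(n)$. By Proposition~\ref{prop:round}, after deleting $\sigma$ vertices and $o(n^2)$ arcs, $G$ becomes a spanning subgraph of $C(r)$. Hence $D^*=0$.

In the second case, take the partition $V_1,\dots,V_N$ from Proposition~\ref{prop:parts}. By Theorem~\ref{thm:main}, its quotient $H$ belongs to $\cC_k$ and is $m$-regular. So each $G[V_i]$ has minimum semidegree at least $r-mn/N-o(n)=(1/k-o(1))|V_i|$, and $D(G[V_i])\le D^*+o(1)$. Choose $H_i\in\cC_k$ and couplings witnessing this.

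We may assume that all the $H_i$ have the same order. Indeed, substitute for every vertex of $H_i$ the digraph $C(\cdot)$ of order $\prod_{j\ne i}|V(H_j)|$, which is $1$ modulo $k$. This does not increase the probability in question.

Now couple $G$ with $H[H_1,\dots,H_N]\in\cC_k$ by choosing $i$ uniformly and using the $i$-th coupling. A change of $o(1)$ in total variation makes the marginal on $V(G)$ uniform. All arcs of $G$ between different parts correspond to arcs of the substitution, and two samples use the same part with probability $1/N$. Thus $D^*\le D^*/N$, and again $D^*=0$.
\end{proof}

\section{Normalized semidegree and open problems}\label{sec:outro}

Grzesik, R\"odl and Volec~\cite{GRV} introduced the parameter
\[
\mu(G):=\max_{\emptyset\ne H\subseteq G}\frac{\delta^\pm(H)}{|V(H)|}.
\]
Let $G$ have finite girth $g>k_0$. A shortest cycle and Theorem~\ref{thm:main} show that
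\[
\frac1g\le\mu(G)<\frac1{g-1},
\]
so $g=\lceil1/\mu(G)\rceil$. Theorem~\ref{thm:stab} describes the upper end of this range. The value $\mu(G)$ approaches $1/(g-1)$ only if $G$ has a subgraph close to a member of $\cC_{g-1}$.

Our results have two limitations. First, we use the indegrees throughout, most importantly in Lemma~\ref{lem:closed}, and we do not know whether the classification holds without them.

\begin{problem}
For large $k$, does every digraph with girth greater than $k$, minimum outdegree $r$ and $kr+1$ vertices belong to $\cC_k$?
\end{problem}

Second, the value of $k_0$ given by the proof is very large, while we know that the classification fails only for $k=2$.

\begin{problem}
Do Theorems~\ref{thm:main} and~\ref{thm:stab} hold for every $k\ge3$?
\end{problem}

\end{document}
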